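# Real curves of positive genus through any generic real points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Welschinger's signed count shows that many real rational plane curves pass through any generic configuration of the appropriate number of real points. In positive genus this count is not invariant. We obtain lower bounds without a signed count. For every δ ≤ d−2, and for δ ≤ (2−ε)d when d is large, an irreducible real δ-nodal curve of degree d passes through any generic d(d+3)/2−δ real points. For fixed δ, a proportion of the complex solutions that is bounded below independently of d is always real. The method extends to every real projective surface having a real component other than a sphere.

## 1. Introduction

A curve is *δ-nodal* if its singularities over ℂ are exactly δ nodes. Through

$$n=\tfrac12 d(d+3)-\delta$$

generic points of the plane pass finitely many δ-nodal curves of degree d. Denote their number by $N_{\mathbb C}(d,\delta)$. The irreducible ones have genus $g=\binom{d-1}{2}-\delta$, and $n=3d-1+g$.

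Let $N_{\mathbb R}(d,\delta)$ be the **minimum** number of real curves among them, over all generic configurations of n real points. Define $N^{\rm irr}_{\mathbb R}(d,\delta)$ likewise, counting only curves irreducible over ℂ. "Generic" always means outside a proper algebraic subset, so the minimum is taken over all chambers of the configuration space.

A basic question of real enumerative geometry is whether $N^{\rm irr}_{\mathbb R}(d,\delta)>0$, and how large this number is [IKS1, §1], [Ga]. Shustin [Sh2] lists two settings in which Welschinger's count fails to be invariant: positive genus and non-nodal singularities. In the second setting he shows, under mild restrictions and with one exception, that no choice of local weights repairs it. We treat the first setting and prove existence and abundance without an invariant.

### Previous results

* **Genus zero.** Welschinger's invariant [We], computed by Mikhalkin's correspondence [Mi], gives existence [IKS1] and logarithmic equivalence of the real and complex counts [IKS2].
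* **One node.** An Euler characteristic computation for pencils gives $N_{\mathbb R}(d,1)\ge n-1$ [IKS1, §4].
* **Non-invariance.** For d ≥ 4 the signed count depends on the configuration, both in genus one and for one node [IKS1, §§3–4].
* **Other settings in positive genus.** Invariant counts exist for del Pezzo surfaces with disconnected real part [Sh1], for genus at most two with conditions on a toric boundary [IS], and for configurations near the tropical limit [Mi], [SS].

For g > 0 and δ ≥ 2, I know of no earlier lower bound valid for all generic real configurations in the plane, apart from the one solution guaranteed when the complex count is odd.

### New results

**Theorem 1.**

(a) If 1 ≤ δ ≤ d−2, then $N^{\rm irr}_{\mathbb R}(d,\delta)\ge1$. The same existence statement holds for generic conjugation-invariant configurations with at least δ(δ+5)/2 real points.

(b) There are absolute constants c > 0 and $d_0$ such that, for $d\ge d_0$ and 1 ≤ δ ≤ 2d−2,

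$$N_{\mathbb R}(d,\delta)\ \ge\ \max\Big\{\Big(\frac{c\,d^2}{\delta^2}\Big)^{\delta},\ \Big(\frac{c\,d^2}{\delta}\Big)^{\delta/2}\Big\}.$$

(c) Let ε > 0. For $d\ge d_0(\varepsilon)$ and 1 ≤ δ ≤ (2−ε)d, we have $N^{\rm irr}_{\mathbb R}(d,\delta)\ge\frac12N_{\mathbb R}(d,\delta)>0$.

For comparison, $N_{\mathbb C}(d,\delta)\le(3d^2)^\delta/\delta!$ (see §6). So in the range of (b), with another absolute constant c′ > 0,

$$N_{\mathbb R}\ge (c'/\delta)^\delta N_{\mathbb C}\qquad\text{and}\qquad N_{\mathbb R}\ge c'^{\,\delta}\sqrt{N_{\mathbb C}}.$$

For fixed δ, the real count therefore has the same order $d^{2\delta}$ as the complex count. Moreover $\log N_{\mathbb R}\sim\log N_{\mathbb C}$ whenever $\log\delta=o(\log d)$.

Theorem 1 rests on a statement about arbitrary linear systems. Let X be a smooth real projective surface, and let S be a component of X(ℝ) **other than a sphere**. The *cogenus* of a reduced curve is the sum of the δ-invariants of its complex singular points. Let $b_k$ be the largest integer b with $\binom b2\le k$, and put

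$$t_k=\begin{cases}0,&\chi(S)<0,\\ 1,&\chi(S)=0,\\ 2b_k,&S\cong\mathbb{RP}^2,\end{cases}\qquad \tau=t_0+\dots+t_{\delta-1}.$$

Let $\mathbb P=P(V)\cong\mathbb{RP}^M$ be the space of real members of a real linear system on X.

**Theorem 2.** Let 1 ≤ δ ≤ M. Let Λ ⊂ ℙ be the common zero set of M−δ linear forms, r of which are evaluations at distinct points of S. Suppose that r ≥ τ and that all members of Λ are reduced. Let H ⊂ Λ be the set of members of cogenus at least δ.

(i) H is nonempty.

(ii) If H consists of δ-nodal curves that are smooth at the r points, then

$$\#H\ \ge\ \Big(\frac{\lfloor (r-\tau)/\delta\rfloor}{4\delta+2}\Big)^{\delta}.$$

**Corollary 3.**

(a) For every δ ≥ 1 there is $c_\delta>0$ with the following property. Let X and S be as above, let L be a real ample line bundle, and let l be sufficiently large. Among the δ-nodal curves of |lL| through any generic dim|lL|−δ points of S, the proportion of real ones is at least $c_\delta$.

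(b) Let X be a real K3 surface with $\operatorname{Pic}(X_{\mathbb C})=\mathbb ZL$, where L is ample and $L^2=2h-2$. Suppose X(ℝ) has a component of negative Euler characteristic. Then, for every 0 ≤ g ≤ h, a real integral curve of |L| of geometric genus g passes through any generic conjugation-invariant set of g points.

For g = 0, lower bounds on K3 surfaces are due to Kharlamov and Răsdeaconu [KR].

**Scope.** The plane problem is not solved in all genera: fixed g > 0 with d → ∞ lies outside the range of Theorem 1. The constants are not optimized.

**Method.** Stratify ℙ by cogenus. On each stratum the real normalizations form a bundle of circles. This makes the hyperplane class vanish there once a few point conditions are imposed. The Lusternik–Schnirelmann cup-length argument then shows that the first δ strata cannot cover Λ. A relative version of the vanishing forces nodes to appear next to prescribed marked points, and varying these points produces many solutions.

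## 2. The hyperplane class on a stratum

### Conventions

Cohomology is singular, with coefficients in 𝔽₂ unless stated otherwise. If Y maps to ℙ and U ⊂ ℙ is open, $H^*(Y,U)$ denotes cohomology relative to the preimage of U. Pullbacks are usually omitted.

Write |x| for the absolute class of a relative class x. For $x,y\in H^1(Y,U)$,

$$|x|\,y=xy=x\,|y|\quad\text{in }H^2(Y,U).\tag{1}$$

We use integration $\pi_!$ along the fibres of a bundle of closed manifolds. For a finite covering this is the transfer, written tr. It commutes with base change and satisfies the projection formula. Consequently, a product of fibre integrals is the integral of the product over the fibre product.

Let w be the generator of $H^1(\mathbb P)$. For q ∈ S, trivialize the line bundle near q and put $U_q=\{[F]:F(q)\ne0\}$. Let $[q]\in H^1(\mathbb P,U_q)$ be the unique lift of w. Its value on a path $[F_t]$ with ends in $U_q$, where $F_t\in V$ is continuous, is 1 exactly when $F_0(q)F_1(q)<0$.

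For a finite set A ⊂ S put

$$U_A=\bigcup_{q\in A}U_q,\qquad [A]=\prod_{q\in A}[q]\in H^{\#A}(\mathbb P,U_A).$$

### The bundle of real circles

Let $W_k\subset\mathbb P$ be the set of reduced curves of cogenus k. Reducedness is open, and cogenus is Zariski upper semicontinuous [Ko, Lemma 21]. Hence $W_k$ is the real locus of a locally closed subvariety, and $\bigcup_{k<\delta}W_k$ is open.

We use the following form of the simultaneous normalization theorem [Ko, Theorem 12]. *A projective family of reduced curves over a seminormal base of characteristic zero has a simultaneous normalization if the Hilbert polynomial of the normalized fibres is locally constant.*

This applies over the seminormalization of the cogenus k locus. Seminormalization is finite, bijective and trivial on residue fields, so it is a homeomorphism on real points. The real loci of the normalized fibres are compact smooth 1-manifolds varying continuously in the $C^1$ sense. They therefore form a locally trivial bundle over $W=W_k$.

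Keep only the circles that map to S. We obtain

$$\mathcal C\xrightarrow{\ \pi\ }\widehat W\longrightarrow W,\qquad \mathrm{ev}:\mathcal C\to S.$$

Here π is a circle bundle, and $\widehat W\to W$ is the finite covering whose fibre is the set of circles. This fibre may be empty.

Let $u_q\in H^2(S,S\setminus q)$ and $u\in H^2(S)$ be the generators. Define

$$a_q=\pi_!\,\mathrm{ev}^*u_q\in H^1(\widehat W,U_q),\qquad a=\pi_!\,\mathrm{ev}^*u=|a_q|.$$

**Lemma 4.** On W we have $[q]=\operatorname{tr}a_q$, and hence $w=\operatorname{tr}a$.

*Proof.* It suffices to evaluate both sides on a semialgebraic loop, or on a semialgebraic path with ends in $U_q$. Lift it to a semialgebraic path $F_t$ in V∖0. The circles over it sweep out a compact surface mapping to S. The value of $\operatorname{tr}a_q$ is the mod 2 degree of this map at q, or at any nearby point x.

The singular points of the curves $F_t=0$ sweep out a set of dimension at most one. Choose x outside this set, and off the finitely many curves at the ends and nonsmooth points of the path. By Sard's theorem we may also assume that all zeros of $t\mapsto F_t(x)$ are simple.

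Each such zero gives exactly one preimage of x, and the map is a local homeomorphism there. So the degree is odd exactly when $F_0(x)F_1(x)<0$. This is the value of [q]. ∎

**Lemma 5.** The class a vanishes on the components of $\widehat W$ whose circles are null-homotopic in S. If χ(S) < 0, then a = 0.

*Proof.* Since S is not a sphere, $u=\alpha\beta$ with $\alpha,\beta\in H^1(S)$. If the circles are null-homotopic, then $\mathrm{ev}^*\alpha$ and $\mathrm{ev}^*\beta$ vanish on the fibres, so they come from the base. Thus $\pi_!\mathrm{ev}^*u=0$.

In general, the value of a on a loop is the mod 2 degree of a map from a torus or a Klein bottle to S. A map of odd degree is injective on $H^1$. This is impossible if $\dim H^1(S)=2-\chi(S)\ge3$. ∎

**Lemma 6.** Let $S\cong\mathbb{RP}^2$, and let T ⊂ S be finite with $\#T\ge2b_k$. Then $a[T]=0$ in $H^*(\widehat W,U_T)$. Consequently $w[T]=0$ in $H^*(W,U_T)$.

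*Proof.* We first show that, for q ≠ q′, on the components with essential (not null-homotopic) circles,

$$a\,a_q\,a_{q'}=0\quad\text{in }H^3(\widehat W,U_q\cup U_{q'}).\tag{2}$$

Let h be the pullback under ev of the generator of $H^1(S)$. It is nonzero on the fibres. By Leray–Hirsch, classes on $\mathcal C$ have unique expansions in 1 and h, also relative to preimages of open sets. Write

$$h^2=\mathrm{ev}^*u=ah+e,\qquad \mathrm{ev}^*u_q=a_qh+e_q.$$

Since $H^3(S,S\setminus q)=0$, we have $h\cdot\mathrm{ev}^*u_q=0$. The coefficient of h in this relation gives $e_q=aa_q$, and hence $e=a^2$. Therefore

$$\mathrm{ev}^*u_q=a_q(h+a),\qquad (h+a)^2=ah.$$

Now $u_qu_{q'}\in H^4(S,S)=0$ gives $aa_qa_{q'}h=0$. This proves (2).

Next, a curve in $W_k$ has at most $b_k$ essential circles. Indeed, any two essential loops in ℝP² meet, and a singular point with s branches has δ-invariant at least $\binom s2$.

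Write $T=\{q_1,\dots,q_m\}$. Consider the (m+1)-fold fibre power of $\widehat W\to W$, and let a superscript (i) denote pullback from factor i, for 0 ≤ i ≤ m. By Lemma 4, a[T] is the transfer to factor 0 of

$$a^{(0)}a_{q_1}^{(1)}\cdots a_{q_m}^{(m)}.\tag{3}$$

By (1), $a^{(i)}a_q^{(j)}=a^{(j)}a_q^{(i)}$ relative to $U_q$. So the first superscript in (3) can be exchanged with any other. It follows that (3) is unchanged by every permutation of the superscripts.

Fix a component of the fibre power. If one of its m+1 circles is null-homotopic, move that superscript to the first position and apply Lemma 5. Otherwise three of the circles coincide, because $m+1>2b_k$. Move their superscripts to the first three positions and apply (2). In both cases (3) vanishes.

The last assertion follows by transfer. ∎

## 3. The covering argument

Keep the hypotheses of Theorem 2.

**Lemma 7.** Let $A_0,\dots,A_{\delta-1}$ be disjoint subsets of the r points, with $m_k=\#A_k$. Let $O_k\subset\mathbb P$ be open. Suppose there are classes

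$$\theta_k\in H^{m_k+1}(\mathbb P,U_{A_k}\cup O_k),\qquad|\theta_k|=w^{m_k+1},$$

that restrict to zero in $H^*(W_k,U_{A_k}\cup O_k)$. Then H is not contained in $\bigcup_kO_k$.

*Proof.* Suppose it is, and put $G_k=U_{A_k}\cup O_k$. There are $M-\delta-\sum m_k$ defining forms of Λ other than the evaluations at $\bigcup A_k$. Their nonvanishing sets, the sets $G_k$, and $\bigcup_{k<\delta}W_k$ form an open cover of ℙ.

Choose a semialgebraic triangulation in which each closed simplex lies in a member of this cover. Let $B_k$ be the union of the closed simplices lying in $G_k$, and put $Y_k=W_k\cup B_k$. Excision of $B_k$ gives

$$H^*(Y_k,G_k)\cong H^*(W_k\setminus B_k,G_k).$$

The class $\theta_k$ vanishes on the right, hence on the left. So $w^{m_k+1}$ vanishes on $Y_k$. It then vanishes on an open neighbourhood of $Y_k$, because a semialgebraic set has a neighbourhood into which it includes by a homotopy equivalence.

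These δ neighbourhoods and the $M-\delta-\sum m_k$ nonvanishing sets cover ℙ, and w vanishes on each of the latter. A product of classes that vanish on the respective members of an open cover is zero. Hence $w^M=0$ in $H^M(\mathbb{RP}^M)$, a contradiction. ∎

## 4. A relative vanishing theorem

Let P ⊂ S be finite, and let C be a reduced real curve through P. Call p ∈ P **quiet** for (C,P) if there is a set I ⊂ C(ℝ), containing p and consisting of smooth points of C, of one of the following two kinds.

* **(Q1)** I is an embedded arc with two distinct endpoints in P, and p is the only point of P in its interior.
* **(Q2)** I is a circle containing at most two points of P. If $S\cong\mathbb{RP}^2$, we also require I to be null-homotopic.

**Proposition 8.** Fix k. Let T, P ⊂ S be disjoint finite sets, with $\#T\ge2b_k$ if $S\cong\mathbb{RP}^2$. Let p ∈ P, and let $H_0\subset\mathbb P$ be a finite set of curves through P for each of which p is quiet. Then there are an open set $O\supset H_0$ and a lift

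$$\theta\in H^*(\mathbb P,U_{T\cup P}\cup O)$$

of $w^{\#T+\#P+1}$ that restricts to zero in $H^*(W_k,U_{T\cup P}\cup O)$.

*Proof.* Put Q = P∖{p}, and order Q linearly.

**Step 1: neighbourhoods.** For each $C\in H_0$ fix a set $I_C$ as in the definition. Choose small open discs $D_x$ around the points x ∈ P, with disjoint closures, such that for every $C\in H_0$:

* if $x\in P\cap I_C$, then C(ℝ) meets $\overline{D_x}$ in one smooth arc transverse to the boundary;
* the union of $I_C$ and these arcs misses the other closed discs.

Choose disjoint small balls $O_C\subset\mathbb P$ around the curves $C\in H_0$, and let O be their union. By the implicit function theorem, for $[F]\in O_C$ the union just described deforms to a smooth arc or circle $J_F\subset\{F=0\}$. For $x\in P\cap I_C$, the set $J_F\cap D_x$ is a single arc containing all zeros of F in $D_x$. The other discs miss $J_F$.

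**Step 2: marked circles.** Let $\mathcal C^Q$ be the fibre power of $\mathcal C\to W=W_k$ indexed by Q. A point of it is a curve together with marks $(s_q)_{q\in Q}$ on its circles. Let $E\subset\mathcal C^Q$ be the open set where $\mathrm{ev}(s_q)\in D_q$ for all q. If Q is empty, then E = W.

Over E the marks are distinct and none lies over $D_p$. The circles fall into four locally constant types:

| Type | Number of marks | Further condition |
|---|---|---|
| I | at least two | none |
| II | at most one | essential, and $S\not\cong\mathbb{RP}^2$ |
| III | at most one | null-homotopic |
| IV | at most one | essential, and $S\cong\mathbb{RP}^2$ |

We orient the circles of types I and II at each of their points s lying over $D_p$.

In type I, s lies on an arc between two consecutive marks. Orient this arc from the smaller label to the larger.

In type II, the two directions around the circle from s give elements $\gamma^{\pm1}$ of $\pi_1(S,p)$, after joining ev(s) to p inside $D_p$. They are distinct because this group is torsion-free. Choose once and for all one element from each such pair, and orient accordingly.

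Both rules are locally constant.

Now consider a point of E over $O_C$. The mark $s_q$ lies on $J_F$ exactly when $q\in I_C$. So the circle containing $J_F$ has type I in case (Q1), and type II or III in case (Q2). In types I and II, the orientation of $J_F\cap D_p$ is determined by C alone.

Orient $D_p$. On $O_C$ choose the continuous unit-norm equation F with the following sign. In types I and II, F is positive to the left of $J_F\cap D_p$. In type III, F is positive on the side of $J_F\cap D_p$ facing the disc bounded by $J_F$. Call this the *preferred equation*.

**Step 3: an integral class.** We construct $z\in H^1(E,U_p;\mathbb Z)$ with two properties.

* **(A)** Modulo 2, w + |z| is the sum of the classes a over the circles of type IV, that is, the transfer of a from those circles.
* **(B)** The restriction of z to the part of E over O is the image, under the connecting homomorphism, of the indicator function of {F(p) > 0}. Here F is the preferred equation.

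On the circles of types I and II, the orientation local system of the fibres has been trivialized over $D_p$. Pull back the generator of $H^2(D_p,D_p\setminus p;\mathbb Z)$. By excision, this gives a class on the union of these circles, with coefficients in that local system and supported on $\mathrm{ev}^{-1}(p)$.

Its fibre integral is a class $z_1\in H^1(E,U_p;\mathbb Z)$. On a path, $z_1$ is the algebraic number of times the oriented arcs sweep over p. We fix its sign so that a passage of p from right to left counts +1. Modulo 2, $|z_1|$ is the sum of the classes a over the circles of types I and II.

To a type III circle missing p, assign the mod 2 degree at p of a null-homotopy, regarded as the integer 0 or 1. This is well defined: every map $S^2\to S$ has even degree, since u is a product of classes of degree one. For an embedded circle, the value is 1 exactly when p lies in the disc it bounds.

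Summing over the type III circles gives a locally constant integer function on the part of E over $U_p$. Let $z_2\in H^1(E,U_p;\mathbb Z)$ be its image under the connecting homomorphism. Then $|z_2|=0$.

Put $z=z_1+z_2$. Property (A) follows from Lemmas 4 and 5. Over $O_C$, the only arc meeting $D_p$ is $J_F\cap D_p$. There z counts the net passages of p from the negative to the positive side of this arc, which is (B).

**Step 4: the class θ.** Write ∂ for the coboundary of singular cochains. At every point of ℙ choose a unit-norm equation, not necessarily continuously, with F(p) > 0 whenever F(p) ≠ 0.

For a path, let κ = 0 if its lift starting at the chosen equation ends at the chosen equation, and let κ = 1 otherwise. This cocycle vanishes on $U_p$ and represents [p].

Let f = 1 at the points of O where the chosen equation is the preferred one, and f = 0 elsewhere. Then κ + ∂f vanishes on O, so it defines a lift $w_O\in H^1(\mathbb P,O)$ of w. Set

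$$\eta=[p]\,w_O\,[T],\qquad\theta=\eta\,[Q].$$

**Step 5: η vanishes on E.** On $O\cap U_p$, the function f is the indicator function in (B). Represent z by an integral cocycle ζ vanishing over $U_p$. Over O, the difference ζ − ∂f is the coboundary of a function vanishing over $O\cap U_p$. Extend that function by zero and subtract its coboundary from ζ. We may thus assume

$$\zeta=0\ \text{ over }U_p,\qquad\zeta=\partial f\ \text{ over }O.$$

For a singular edge σ with terminal point $\sigma_1$, put

$$\beta(\sigma)=\tfrac12\,\zeta(\sigma)\big(\zeta(\sigma)+1\big)+\zeta(\sigma)f(\sigma_1)\pmod2.$$

The identity $\binom{x+y+1}2=\binom{x+1}2+\binom{y+1}2+xy$ gives

$$\partial\beta=\zeta\smile(\zeta+\partial f)\pmod 2.$$

The cochain β vanishes over $U_p$. It also vanishes over O. Indeed, there a nonzero value of ζ(σ) is either 1 with $f(\sigma_1)=1$, or −1 with $f(\sigma_1)=0$, and β(σ) = 0 in both cases.

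Since $U_p$ and O are open, the cochains vanishing on simplices over either of them compute $H^*(E,U_p\cup O)$. Let $x\in H^1(E,U_p)$ and $x'\in H^1(E,O)$ be the mod 2 classes of ζ and ζ + ∂f. We have shown that xx′ = 0 in $H^2(E,U_p\cup O)$. Also |x| = |x′|.

The cocycle κ + ζ vanishes mod 2 over both sets, so it defines $\rho\in H^1(E,U_p\cup O)$. On E we have $[p]=x+\rho$ and $w_O=x'+\rho$. Hence

$$[p]\,w_O=xx'+\rho\,(|x|+|x'|+|\rho|)=\rho\,|\rho|.$$

By (A), |ρ| is the transfer of a from the circles of type IV. If $S\not\cong\mathbb{RP}^2$, there are none. If $S\cong\mathbb{RP}^2$, Lemma 6 and the projection formula give |ρ|[T] = 0 relative to $U_T$. In either case η = 0 in $H^*(E,U_p\cup O\cup U_T)$.

**Step 6: conclusion.** By Lemma 4, the restriction of θ to W is the integral over the fibres of $\mathcal C^Q\to W$ of

$$\eta\cdot\prod_{q\in Q}\mathrm{ev}_q^*u_q,$$

where $\mathrm{ev}_q$ is evaluation at the mark $s_q$.

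This product is a class relative to the complement of a closed set on which $\mathrm{ev}(s_q)=q$ for all q. That closed set lies in E. By excision, the product is determined by its restriction to E, which is zero by Step 5. So θ restricts to zero on W. ∎

## 5. Proof of Theorem 2

**(i)** Choose disjoint subsets $A_k$ of the r points with $\#A_k=t_k$, and take $O_k=\varnothing$. The classes required in Lemma 7 are as follows.

* If χ(S) < 0, take $\theta_k=w$, by Lemmas 4 and 5.
* If $S\cong\mathbb{RP}^2$, take $\theta_k=w[A_k]$, by Lemma 6.
* If χ(S) = 0, use Proposition 8 with $P=A_k$ and $T=H_0=\varnothing$. Its proof then gives O = ∅.

Lemma 7 shows that H is nonempty.

**(ii)** We may assume H is finite. Choose pairwise disjoint subsets $T_k,P_k$ of the r points, for 0 ≤ k < δ, with $\#T_k=t_k$. For C ∈ H, let $\nu_k(C)$ be the number of points of $P_k$ that are not quiet for $(C,P_k)$. We claim that

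$$\sum_{C\in H}\ \prod_{k=0}^{\delta-1}\nu_k(C)\ \ge\ \prod_{k=0}^{\delta-1}\#P_k.\tag{4}$$

Fix $(p_k)\in\prod P_k$. Let $H^{(k)}\subset H$ consist of the curves for which $p_k$ is quiet. Apply Proposition 8 to $T_k,P_k,p_k,H^{(k)}$, and then Lemma 7 with $A_k=T_k\cup P_k$. We obtain a curve C ∈ H for which no $p_k$ is quiet. Summing over all tuples $(p_k)$ proves (4).

We now describe the points that are not quiet. Walk from $p\in P_k$ along the real normalization of C, in each direction, until reaching a point of $P_k$, possibly p itself. Suppose neither walk meets a preimage of a node. If the circle carries at least three points of $P_k$, then (Q1) holds. Otherwise the whole circle consists of smooth points, and (Q2) holds unless the circle is essential in ℝP². There is at most one such exceptional circle, since any two would meet. Thus:

> **(∗)** With at most two exceptions, from each non-quiet point of $P_k$ one can walk to a preimage of a node without meeting another point of $P_k$.

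There are at most 2δ such preimages, and each can be approached from two sides. Hence $\nu_k(C)\le4\delta+2$. Taking $\#P_k=\lfloor(r-\tau)/\delta\rfloor$ in (4) proves (ii). ∎

## 6. Proof of Theorem 1

### Generic configurations

Let 1 ≤ δ ≤ 2d−2 and M = d(d+3)/2, so that n = M − δ.

The classical dimension theorem for Severi varieties, which includes reducible curves, says the following [CH, §2]. *Reduced plane curves of degree d and cogenus at least δ form a set of dimension at most n. Those among them that are not δ-nodal form a set of dimension less than n.*

Nonreduced curves $G^2G'$ with deg G = j form a set of dimension

$$\tfrac12j(j+3)+\tfrac12(d-2j)(d-2j+3).$$

This is convex in j. Checking j = 1 and j = d/2 shows that it is at most M − 2d + 1, which is less than n.

A family of dimension less than n has no member through n generic points. Likewise, the configurations lying on a δ-nodal curve with one of their points at a node form a set of dimension at most 2n−1.

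So for a generic conjugation-invariant configuration, all curves through it are reduced. Those of cogenus at least δ are finite in number, δ-nodal, and smooth at the given points. Each conjugate pair imposes two real linear conditions. Theorem 2 and inequality (4) therefore apply whenever there are at least τ real points.

The inequality $\binom b2\ge2b-3$ gives $2b_k\le k+3$. Also $b_k\le1+\sqrt{2k}$. Hence

$$\tau\le\tfrac12\delta(\delta+5),\qquad\tau=O(\delta^{3/2}).\tag{5}$$

We also need an upper bound for the complex count. A δ-nodal curve through the points, with an ordering of its nodes, is an isolated solution of the 3δ equations $\nabla F(x_i)=0$ on $\mathbb{CP}^\delta\times(\mathbb{CP}^2)^\delta$. Each equation has degree 1 in F and degree d−1 in one $x_i$. The multihomogeneous Bézout inequality gives

$$N_{\mathbb C}(d,\delta)\le\big(3(d-1)^2\big)^\delta/\delta!.\tag{6}$$

### Part (a)

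If d ≥ δ+2, then n ≥ δ(δ+5)/2 + 5. By (5) and Theorem 2(i), a real δ-nodal curve exists in both situations of (a). It is irreducible, because a reducible nodal curve of degree d has at least d−1 nodes.

### Part (b)

Set aside τ points to form the sets $T_k$. By (5), for large d there remain $n'\ge d^2/3$ points. Theorem 2(ii) gives

$$N_{\mathbb R}(d,\delta)\ge\Big(\frac{d^2}{24\delta^2}\Big)^\delta.$$

For the second bound, we choose the sets $P_k$ by the polynomial partitioning method of Guth and Katz. Their form of the polynomial ham sandwich theorem says the following [GK, §4]. *For any m finite subsets of ℝ², there is a nonzero polynomial of degree $O(\sqrt m)$ whose positive set and negative set each contain at most half of each subset.*

Take an affine chart containing all the points, and choose s with $4\delta\le2^s<8\delta$. Repeated bisection gives polynomials $f_1,\dots,f_s$ such that each of the $2^s$ regions defined by their strict signs contains at most $n'/2^s$ of the remaining points.

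Let Z be the union of the curves $f_i=0$ and the line at infinity. Its degree is $D=O(\sqrt\delta)$, which is less than d for large d. By genericity, Z contains at most $D(D+3)/2\le n'/4$ of the points.

The regions with fewer than $n'/2^{s+1}$ points contain at most n′/2 points in total. The other regions therefore contain at least n′/4 points, so there are at least $2^s/4\ge\delta$ of them. Let $P_0,\dots,P_{\delta-1}$ be the point sets of δ such regions. Then

$$\#P_k\ge \frac{n'}{16\delta}.$$

Fix C ∈ H. Stop each walk in (∗) when it first reaches a preimage of a node or a point over Z. The walk lies on an irreducible component of C not contained in Z. By Bézout's theorem there are at most 2δ + dD possible stopping points, for all k together.

Until it stops, a walk stays in one sign region. So the stopping point and the side of approach determine k. They then determine the starting point, which is the first point of $P_k$ met on walking back. Hence

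$$\sum_k\nu_k(C)\le2(2\delta+dD)+2\delta\le K\,d\sqrt\delta$$

for an absolute constant K. The arithmetic–geometric mean inequality gives $\prod_k\nu_k(C)\le(Kd/\sqrt\delta)^\delta$. Now (4) yields

$$\#H\ \ge\ \Big(\frac{d^2}{48\delta}\cdot\frac{\sqrt\delta}{Kd}\Big)^\delta=\Big(\frac{d}{48K\sqrt\delta}\Big)^\delta.$$

This proves (b).

### Part (c)

We may assume d−1 ≤ δ ≤ (2−ε)d. For large d we have δ < 2(d−2). A reducible δ-nodal curve is then the union of a line and a curve of degree d−1 with j = δ−d+1 nodes.

The line passes through at most two of the points. The other curve moves in a family of dimension at most n−2, so it passes through at most n−2 of them. By (6), the number of reducible complex solutions is at most

$$\binom n2\frac{(3d^2)^j}{j!}\ \le\ \binom n2\,d^{\,j}e^{3d}.$$

By (b), every generic real configuration has at least $d^{\delta/2}e^{-O(d)}$ real solutions. Since

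$$\delta/2-j\ge\varepsilon d/2-1,$$

the ratio of the first number to the second tends to zero, uniformly in δ and in the configuration. This proves (c). ∎

## 7. Proof of Corollary 3

**(a)** For large l, the bundle lL is δ-very ample and has no higher cohomology. We use two results of Kool, Shende and Thomas [KST, Proposition 2.1 and §4].

* The δ-nodal locus in |lL| has codimension δ. Nonreduced curves, and all other curves of cogenus at least δ, have larger codimension.
* The degree of the δ-nodal locus is a universal polynomial of degree δ in $(lL)^2$, $lL\cdot K_X$, $K_X^2$ and $c_2(X)$.

By the first result and the dimension count of §6, Theorem 2(ii) applies with

$$r=\dim|lL|-\delta\sim\tfrac12l^2L^2.$$

It gives at least $(1-o(1))\big(r/(\delta(4\delta+2))\big)^\delta$ real curves. By the second result, for large l the complex count is at most $K_\delta r^\delta$, where $K_\delta$ depends only on δ.

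**(b)** The class of L is conjugation-invariant and X(ℝ) is nonempty, so L is real. The system |L| has dimension h, and all its members are integral of arithmetic genus h.

Theorem 2(i), with τ = 0 and δ = h−g, gives a real member through the points of geometric genus at most g. For g = h this is immediate. On a K3 surface, integral curves of geometric genus g′ move in families of dimension at most g′ [Ch, §3]. Since the g points are generic, the genus is exactly g. ∎
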